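\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\fm}{\mathfrak{m}}

\title[Small data shocks for Klein--Gordon equations on the circle]{Shocks from arbitrarily small data through fast diffusion channels in quasilinear Klein--Gordon equations on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For almost every mass, small smooth solutions of Hamiltonian quasilinear Klein--Gordon equations on the circle are known to exist almost globally. We prove that they need not be global. For every mass $m>0$ and every genuinely nonlinear speed $c$, apart from an explicit family of codimension two, the equation $u_{tt}-c(u_x)^2u_{xx}+mu=0$ has data arbitrarily close to zero in $C^\infty$ whose solutions form a shock in finite time. The same follows for the electron Euler--Poisson system on every flat torus, in contrast with the Euclidean case. The proof locks the characteristics of a small quasi-periodic wave in a resonance of high order. This opens a fast diffusion channel along which a short wave is compressed until it breaks.
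\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with small, spatially periodic solutions of two conservative equations:
\begin{itemize}
\item The quasilinear Klein--Gordon equation
\begin{equation}\label{KG}
u_{tt}-c(u_x)^2u_{xx}+mu=0,\qquad x\in\mathbb{T}:=\R/2\pi\Z,
\end{equation}
where $m>0$ and $c$ is smooth and positive near $0$.
\item The Euler--Poisson system for electrons on a flat torus of dimension $d\geq1$,
\begin{equation}\label{EP}
\varrho_t+\operatorname{div}(\varrho\mathbf v)=0,\qquad
\mathbf v_t+\mathbf v\cdot\nabla\mathbf v+\frac{\nabla p(\varrho)}{\varrho}=\nabla\phi,\qquad \Delta\phi=\varrho-1 .
\end{equation}
\end{itemize}
For both we construct solutions that start as close to equilibrium as we wish, in any prescribed $C^s$ norm, and develop a shock in finite time. There is no restriction on the mass or on the torus. The statements are in Section \ref{sec:main}.

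Equation \eqref{KG} is Hamiltonian and the quadratic part of its energy is positive definite, so the origin is an elliptic equilibrium. For $m=0$ and $c'(0)\neq0$, small periodic waves break, by the classical argument of Lax \cite{Lax}. A positive mass introduces dispersion, and Birkhoff normal forms then give \emph{almost global existence}: for almost every $m$ and every $\mathtt N$ there is $s$ such that data of size $\delta$ in $H^s$ generate solutions that live for a time $\gtrsim\delta^{-\mathtt N}$. This was proved for semilinear equations in \cite{Bam,BDGS}, and by Delort \cite{Del12} for polynomial Hamiltonian quasilinear equations on the circle. These theorems leave open whether small solutions are global. We show that in the quasilinear case the answer is no.

\smallskip

Our starting point is an idea of Giuliani \cite{Giu}, which goes back to examples of Nekhoroshev \cite{Nek}. One arranges a resonance whose Hamiltonian has no convex integrable part. Nothing then pushes an orbit out of the resonance, and the actions drift along a \emph{fast diffusion channel}. The model relevant here is
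\begin{equation}\label{toy}
H(\varphi,J)=\gamma J\cos\varphi,\qquad \dot\varphi=\gamma\cos\varphi,\qquad \dot J=\gamma J\sin\varphi .
\end{equation}
On the invariant line $\{\varphi=\pi/2\}$ we have $J(t)=J(0)e^{\gamma t}$, however small $\gamma>0$ is. In \cite{Giu} the channel joins finitely many Fourier modes, the resonance is created by a potential, and the equation depends on the growth to be achieved.

In \eqref{KG} the required degeneracy is built into the equation. A short wave moving to the right on a background $U$ follows the Hamiltonian $c(U_x(t,x))\xi$, which is linear in the wavenumber $\xi$. If a harmonic of $U$ travels at exactly the mean speed of the characteristics, the resonant model is \eqref{toy}, with $J$ proportional to $\xi$. The channel then reaches infinite frequency. The difficulty is that, for almost every $m$, the linear frequencies satisfy no such resonance, of any order. We create one by combining many modes and correcting the remaining mismatch with their amplitudes.

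\smallskip

In Euclidean space, dispersion does prevent small shocks. For \eqref{EP}, global regularity of small, localized, neutral, irrotational solutions was proved by Guo \cite{Guo} in $\R^3$, by Ionescu--Pausader \cite{IP} and Li--Wu \cite{LW} in $\R^2$, and by Guo--Han--Zhang \cite{GHZ} on $\R$ for the cubic pressure law. See \cite{Del01} for quasilinear Klein--Gordon equations on $\R$ under a null condition. On two-dimensional tori, Zheng \cite{Zheng} obtained lower bounds for the lifespan. Singularities are known for large data in Euler--Poisson models \cite{WC}, and for small data in some non-Hamiltonian Klein--Gordon equations \cite{KT}. The short wave limit of \eqref{KG} is the reduced Ostrovsky equation. Its solutions can break \cite{LPS}, but it is integrable and its small smooth solutions on the line are global \cite{GP}.

For Hamiltonian equations on tori, instability of the origin has mostly been studied through the growth of Sobolev norms, following \cite{CKSTT}. Unbounded growth for the cubic Schr\"odinger equation was recently obtained by Chen \cite{Chen}. These solutions are global. The work closest to ours is that of Maspero--Murgante \cite{MM}, to whom the use of a resonant transport field in a quasilinear equation is due. For a fractional Schr\"odinger equation they generate such a field with two modes, prove finite but arbitrarily large growth of Sobolev norms, and leave open whether a singularity follows. Tuning a frequency to a high order resonance by means of an action appears in the finite dimensional examples of Fayad \cite{Fay}. To our knowledge, Theorem \ref{thm:KG} gives the first example of blow-up from data arbitrarily small in $C^\infty$ for a Hamiltonian PDE on a compact manifold that enjoys almost global existence.

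\section{Main results}\label{sec:main}

For an integer $s\geq1$ we set
\[
|u(t)|_s:=\|u(t)\|_{C^s}+\|u_t(t)\|_{C^{s-1}},\qquad |u(t)|_*:=\|u(t)\|_{H^{1/2}}+\|u_t(t)\|_{H^{-1/2}} .
\]
We use the classical local theory of hyperbolic systems \cite[Chapter V]{Daf}. Smooth data with $u_x$ small generate a unique smooth solution on a maximal interval $[0,T_{\max})$. If $T_{\max}<\infty$ and $|u(t)|_1$ stays small, then $|u(t)|_2$ is unbounded.

\subsection*{Notations}
For $n\in\Z^r$ we put $|n|:=\sum|n_a|$, and $\xi(n):=\xi\cdot n$ for any vector $\xi$. We write $e_1,\dots,e_r$ for the canonical basis and $\one:=(1,\dots,1)$. Subsets of $\{1,\dots,r\}$ are identified with their indicator vectors. The symbols $\lesssim$, $\asymp$, $O(\cdot)$, $o(\cdot)$ refer to a parameter $\mu\to0$ and are uniform in $(t,x)$. The letter $C$ is reserved for constants that depend only on the equation.

\medskip

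We assume that, at $v=0$,
\begin{equation}\label{H}
c'\neq0\qquad\text{and}\qquad \big(c\,c'',\ 4c^2c'''\big)\neq\big(3(c')^2,\ 45(c')^3\big).
\end{equation}

\begin{theorem}\label{thm:KG}
Let $m>0$ and assume \eqref{H}. For every integer $s\geq4$ there are $\delta_0,\mathtt N>0$ with the following property. For each $\delta\in(0,\delta_0]$, equation \eqref{KG} has a solution whose data are trigonometric polynomials of zero mean with $|u(0)|_s\le\delta$, and such that
\begin{equation}\label{concl}
T_{\max}\le\delta^{-\mathtt N},\qquad \sup_{t<T_{\max}}|u(t)|_1\le\delta,\qquad \limsup_{t\to T_{\max}}\|u_{tx}(t)\|_{L^\infty}=\infty .
\end{equation}
Moreover, \eqref{concl} holds for all smooth data in a $C^2\times C^1$ neighborhood of these data.
\end{theorem}

\noindent We add a few remarks.
\begin{itemize}
\item The theorem applies to $u_{tt}-u_{xx}+mu=\partial_x(u_x^2)$ for every $m>0$, in particular for the non-resonant masses of \cite{Del12}. For this equation, the regularity $s$ in the almost global existence theorem must therefore tend to infinity with $\mathtt N$.
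\item Not every small solution breaks, since there are small periodic traveling waves.
\item The first condition in \eqref{H} is genuine nonlinearity. The second is used only in Proposition \ref{prop:Gamma}. We make no claim when \eqref{H} fails, and we do not optimize $\mathtt N$.
\end{itemize}

The second result shows that the theorems of \cite{Guo,IP,LW,GHZ} have no periodic analogue.

\begin{theorem}\label{thm:EP}
Consider \eqref{EP} on any flat torus, with $p(\varrho)=K\varrho^{\mathtt g}$ and $K,\mathtt g>0$. For all $s\in\mathbb N$ and $\delta>0$ there are smooth, neutral, irrotational data with $\|(\varrho_0-1,\mathbf v_0)\|_{C^s}\le\delta$ whose solution has a finite lifespan. Up to the blow-up time $\|(\varrho-1,\mathbf v)\|_{L^\infty}\le\delta$, while $\|\nabla\mathbf v\|_{L^\infty}$ is unbounded.
\end{theorem}

\subsection{Scheme of the proofs}
We construct a formal quasi-periodic solution from $r$ modes with wavenumbers of order $\mu^{-1}$, and we put its characteristics in normal form (Lemma \ref{lem:formal}). The resonant coefficient is a rational function of the frequencies. We prove that it is not identically zero for arbitrarily large $r$ (Proposition \ref{prop:Gamma}). When $r$ is large, exponential sums provide wavenumbers that satisfy the resonance up to a high power of $\mu$ (Lemma \ref{lem:dio}). Very small amplitudes then make it exact, and we obtain the model \eqref{toy} (Lemma \ref{lem:model}).

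Perturbations of this background grow exponentially in the energy norm. In the wave action norm $|\cdot|_*$ they grow only polynomially (Proposition \ref{prop:lin}). This allows us to follow a short wave down the channel until a Riccati equation forces it to break. Theorem \ref{thm:EP} follows by passing to Lagrangian coordinates.

\section{Proof of Theorem \ref{thm:KG}}

Rescaling $t$, $x$ and $u$, we may assume that $m=1$, that $x$ lives on a circle of some length $L$, and that
\[
c(v)=1+v+c_2v^2+c_3v^3+\dots,\qquad (c_2,c_3)\neq(3/2,\,15/8).
\]
The wavenumbers belong to $\Lambda:=(2\pi/L)\Z$, and the equation reads
\begin{equation}\label{eq}
u_{tt}-u_{xx}+u=\partial_x\sigma(u_x),\qquad \sigma(v):=\int_0^v(c^2-1)=v^2+\frac{1+2c_2}{3}v^3+\dots
\end{equation}

\subsection{Formal solutions and normal form of the characteristics}
Let $r\geq3$, $\mu>0$, $\lambda\in(\R\setminus\{0\})^r$ and $\lambda^{-1}:=(1/\lambda_a)_a$. We parametrize $r$ points of the hyperbola $\omega^2=k^2+1$ by
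\begin{equation}\label{param}
\kappa_a:=\tfrac12(\lambda_a^{-1}-\mu^2\lambda_a),\qquad k_a:=\kappa_a/\mu,\qquad \omega_a:=k_a+\mu\lambda_a ,
\end{equation}
and we put
\[
\Delta(n):=1+k(n)^2-\omega(n)^2=1-\lambda(n)\,\lambda^{-1}(n).
\]
The harmonic $\one$ travels at speed one exactly when $\lambda$ lies in
\[
\Pi:=\{\lambda:\ \lambda(\one)=0\}.
\]

\begin{lemma}\label{lem:alg}
Let $l_i$ be finitely many nonzero, pairwise non-proportional linear forms, and let $A_i\in\mathbb C$. If $(\sum A_i/l_i)(\sum\overline{A_i}\,l_i)\equiv1$, then exactly one $A_i$ is nonzero, and it has modulus one.
\end{lemma}
\begin{proof}
The first factor has a pole along $\{l_i=0\}$ whenever $A_i\neq0$. It is the reciprocal of a linear form, so it has exactly one polar hyperplane.
\end{proof}

It follows that none of the functions
\begin{equation}\label{denoms}
\Delta(n)\ \ (n\neq\pm e_a),\qquad \lambda(n)\ \ (n\notin\Z\one),\qquad \lambda^{-1}(n)\ \ (n\neq0)
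\end{equation}
vanishes identically on $\Pi$. For the last two families this is immediate.

We work with formal series in $z,\bar z\in\mathbb C^r$ and set $I_a:=z_a\bar z_a$. The monomial $z^\alpha\bar z^{\alpha'}$ is said to have \emph{harmonic} $n=\alpha-\alpha'$, and $\partial_\xi$ is the operator that multiplies it by $\ii\,\xi(n)$. Later we substitute
\begin{equation}\label{subst}
z_a=z_a^0\,e^{\ii(k_ax-\Omega_at)},\qquad \Omega_a:=k_a+\mu\nu_a(I).
\end{equation}
Then $\partial_x=\mu^{-1}\partial_\kappa$ and $\partial_t+\partial_x=-\mu\partial_\nu$. For $u_x=\mu^2V$, equation \eqref{eq} gives
\begin{equation}\label{eqV}
(1+2\partial_\kappa\partial_\nu+\mu^2\partial_\nu^2)V=\partial_\kappa^2\big(\mu^{-4}\sigma(\mu^2V)\big).
\end{equation}
Put $\sC:=\mu^{-2}(c(\mu^2V)-1)$. The two families of characteristics will be normalized by the coordinates $x\mp t+\mu\beta^\pm$, where
\begin{align}
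\sC\,(1+\partial_\kappa\beta^+)-\partial_\nu\beta^+&=g\big(ze^{\ii\kappa\beta^+},\bar ze^{-\ii\kappa\beta^+}\big),\label{eq+}\\
\mu^2\sC\,(1+\partial_\kappa\beta^-)+(2\partial_\kappa+\mu^2\partial_\nu)\beta^-&=g^-(I).\label{eq-}
\end{align}

\begin{lemma}[Normal form]\label{lem:formal}
Equations \eqref{eqV}--\eqref{eq-} have a real-valued formal solution such that:
\begin{itemize}
\item[(i)] $\nu=\lambda+O(I)$ and $V=\sum(z_a+\bar z_a)+O(|z|^2)$, where the remainder does not contain the harmonics $0,\pm e_a$;
\item[(ii)] $\beta^\pm=O(|z|)$, $\beta^+$ contains no harmonic in $\Z\one$, and $g$ contains only harmonics in $\Z\one$;
\item[(iii)] $V$ and $g$ have real coefficients. All coefficients are rational in $(\lambda,\mu)$, and their denominators are products of the functions \eqref{denoms} and $1+\mu^2\lambda_a^2$.
\end{itemize}
\end{lemma}
\begin{proof}
We argue by induction on the degree. For $\nu=\lambda$, the operator on the left of \eqref{eqV} multiplies the harmonic $n$ by $\Delta(n)$. This determines the harmonics $n\neq\pm e_a$, and the harmonic $0$ vanishes because of the factor $\partial_\kappa^2$. On the harmonic $e_a$ the left side is
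\[
-\big[(\lambda_a^{-1}+\mu^2\lambda_a)(\nu_a-\lambda_a)+\mu^2(\nu_a-\lambda_a)^2\big]z_a,
\]
and the right side is $z_a$ times a series in $I$. This determines $\nu_a$. The harmonic $-e_a$ gives the same equation, by the symmetry $z\leftrightarrow\bar z$.

At degree $l$, equations \eqref{eq+} and \eqref{eq-} prescribe $\partial_\lambda\beta^+_l+g_l$ and $\partial_{\lambda^{-1}}\beta^-_l-g^-_l$ in terms of $V$ and of terms of lower degree. They are solved by dividing by $\ii\lambda(n)$ and $\ii\lambda^{-1}(n)$. The coefficients of $\beta^\pm$ are purely imaginary.
\end{proof}

We write
\begin{equation}\label{defG}
g=g_0(I)+G(I)\,(z_1\cdots z_r+\bar z_1\cdots\bar z_r)+O(|z|^{2r}),\qquad \mathcal D:=\nu(\one)-\kappa(\one)\,g_0 .
\end{equation}
Thus $G$ is the strength of the resonance and $\mathcal D$ is its detuning.

We need the terms of first order in $I$ at $\mu=0$, where $\kappa_a=1/(2\lambda_a)$. Let
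\begin{equation}\label{Theta}
\Theta(\eta,\kappa):=2\eta\sum_\pm\frac{(\eta\pm\kappa)^2}{(\eta\pm\kappa)(\eta^{-1}\pm\kappa^{-1})-1}=\frac{4\eta^3\kappa^2(\eta^2+\kappa^2)}{\eta^4+\eta^2\kappa^2+\kappa^4},
\end{equation}
and $\Theta_{ab}:=(1-\frac12\delta_{ab})\Theta(\kappa_a,\kappa_b)$. For $a\neq b$, the quadratic term of $V$ with harmonic $n=e_a\pm e_b$ has coefficient $-2\kappa(n)^2/\Delta(n)$. For $n=2e_a$ it has half this value. Hence, at $\mu=0$ and up to $O(I^2)$,
\begin{equation}\label{twist}
\nu_a=\lambda_a+\sum_b\Theta_{ab}I_b,\qquad g_0=4\sum_b\kappa_b^2I_b,\qquad \mathcal D=\lambda(\one)+\tau\cdot I,
\end{equation}
where $\tau_b:=\sum_a\Theta_{ab}-4\kappa(\one)\kappa_b^2$.

\subsection{Non-vanishing of the resonant coefficient and of the twist}
Let $\Gamma_r(\lambda,\mu):=G|_{I=0}$. The induction in the next proof imitates the factorization of tree amplitudes at their poles.

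\begin{proposition}\label{prop:Gamma}
$\Gamma_r$ is a polynomial in $\mu$ of degree at most $4r$. If $3$ divides $r$, its restriction to $\lambda\in\Pi$ is not identically zero.
\end{proposition}
\begin{proof}
We may compute modulo all $\bar z_a$ and $z_a^2$, so that $\nu=\lambda$. For $B\subset\{1,\dots,r\}$, a subscript $B$ denotes the coefficient of $z^B:=\prod_{a\in B}z_a$. Put $\rho:=1+\partial_\kappa\beta^+$. Then
\begin{equation}\label{rec}
V_B=-\frac{\kappa(B)^2}{\Delta(B)}\big[\mu^{-4}\sigma(\mu^2V)\big]_B,\qquad
\rho_B=\frac{\kappa(B)}{\lambda(B)}[\sC\rho]_B,\qquad \Gamma_r=[\sC\rho]_{\{1,\dots,r\}} .
\end{equation}
The first formula holds for $|B|\geq2$ and the second for $0<|B|<r$. By induction, $V_B$ and $\sC_B$ have degree at most $4|B|-4$ in $\mu$, and $\rho_B$ has degree at most $4|B|$. This proves the first claim. For the second we may set $\mu=1$.

\smallskip
\noindent\textbf{The case $r=3$.} On $\Pi$ put $Q:=\frac12\sum\lambda_a^2$, $P:=\lambda_1\lambda_2\lambda_3$ and $K:=\kappa(\one)=-Q/(2P)$. Then $\Delta(\one)=1$, $\Delta(\{1,2\})=2K\lambda_3$, and
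\[
\rho_a=\frac{\lambda_a^{-2}-1}{2},\qquad \chi_{12}:=\frac{\kappa_1+\kappa_2}{\lambda_1+\lambda_2}=\frac12\Big(\frac{\lambda_3}P-1\Big),\qquad V_{12}=-\frac{\lambda_3}{4K}\Big(1-\frac{\lambda_3}P\Big)^2 .
\]
Also $\sC_{12}=V_{12}+2c_2$ and $\rho_{12}=\chi_{12}(\sC_{12}+\rho_1+\rho_2)$. We use the identities $\sum\lambda_a^3=3P$, $\sum\lambda_a^4=2Q^2$, $\sum\lambda_a^{-1}=2K$ and $\sum\lambda_a^{-2}=4K^2$. With cyclic sums, they give $\sum V_{12}=\frac3{2Q}-2$ and
\begin{align*}
\sC_{123}&=-K^2\Big(\frac3Q-2+4c_2\Big)+2c_2\Big(\frac3{2Q}-2\Big)+6c_3,\\
\sum\sC_{12}(\rho_3+\chi_{12})&=\frac94-\frac9{2Q}+\frac{2K^2}Q+2c_2(2K^2-3),\\
\sum\chi_{12}(\rho_1+\rho_2)&=\frac32-2K^2+\frac{K^2}Q .
\end{align*}
Adding the three lines we obtain
\begin{equation}\label{Gamma3}
\Gamma_3=\frac{6c_2-9}{2Q}+6c_3-10c_2+\frac{15}4 .
\end{equation}
This vanishes identically only for the excluded pair $(c_2,c_3)=(3/2,15/8)$.

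\smallskip
\noindent\textbf{From $r-3$ to $r\geq6$.} Let $B=\{1,2,3\}$ and let $B'$ be its complement. We work on $\Pi$, near a generic point of the hyperplane $\{\lambda(B)=0\}$. On this hyperplane the $\lambda_a$ are pairwise non-proportional. By Lemma \ref{lem:alg}, the only denominators in \eqref{rec} that vanish there are $\lambda(B)$ and $\lambda(B')=-\lambda(B)$.

Let $\mathcal L:=\sC\partial_\kappa-\partial_\lambda$. Run the recursion without removing the harmonics $B$, $B'$, $\one$. It produces a series $\beta$ and coefficients $\Gamma,\Gamma',\Gamma''$, all regular at our point, such that
\[
\sC+\mathcal L\beta=\Gamma w+\Gamma'w'+\Gamma''z^{\one},\qquad w:=z^Be^{\ii\kappa(B)\beta},\quad w':=z^{B'}e^{\ii\kappa(B')\beta}.
\]
On the hyperplane, $\Gamma$ and $\Gamma'$ are $\Gamma_3$ and $\Gamma_{r-3}$ in the respective variables. Since $w^2=0$ and $ww'=z^\one$,
\[
\mathcal Lw=\ii\big(\kappa(B)(\sC+\mathcal L\beta)-\lambda(B)\big)w=\ii\kappa(B)\Gamma'z^\one-\ii\lambda(B)w,
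\]
and likewise for $w'$. Hence $\tilde\beta:=\beta+(\Gamma w-\Gamma'w')/(\ii\lambda(B))$ satisfies
\[
\sC+\mathcal L\tilde\beta=\Big(\Gamma''+\frac{\kappa(B)-\kappa(B')}{\lambda(B)}\,\Gamma\,\Gamma'\Big)z^\one .
\]
This equation forces $\tilde\beta$ to agree with $\beta^+$ up to a multiple of $z^\one$, and $\mathcal Lz^\one=0$ on $\Pi$. So the bracket equals $\Gamma_r$. By the induction hypothesis it has a pole along the hyperplane, and therefore it is not identically zero.
\end{proof}

The next lemma will allow us to keep the resonance $\mathcal D=0$ while detuning all the others. We set $\mu=0$. For $n\notin\Z\one$ let $\eta_1,\eta_2$ be the roots of
\begin{equation}\label{roots}
\eta^2-\kappa(n)\eta+\frac{\kappa(n)}{2\lambda(n)}=0,
\end{equation}
and put $\fm_b(n):=\Theta(\eta_1,\kappa_b)+\Theta(\eta_2,\kappa_b)-\sum_an_a\Theta_{ab}$.

\begin{lemma}\label{lem:twist}
Let $r\geq4$, $|n|\geq3$ and $n\notin\Z\one$. There are $a\neq b$ such that $\fm_a(n)\tau_b-\fm_b(n)\tau_a$ is a well defined, nonzero rational function on $\Pi$.
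\end{lemma}
\begin{proof}
If $n$ has at least four nonzero entries, take any $a,b$ with $n_a\neq n_b$. Otherwise take $n_a=0\neq n_b$. Let $\zeta:=e^{2\pi\ii/3}$, and let $\Sigma$ be the hyperplane $\{\kappa_a=\zeta\kappa_b\}$ in the complexification of $\Pi$. On $\Sigma$ the forms $\lambda_i$, $i\neq a$, are pairwise non-proportional, and $\lambda(n)\not\equiv0$.

We claim that, if $\varpi^6=1$, then $\eta=\varpi\kappa_b$ is not identically a root of \eqref{roots} on $\Sigma$. Otherwise $(\kappa(n)-\eta)(2\lambda(n)-1/\eta)\equiv1$, that is,
\[
\Big(\frac A{\lambda_b}+\sum_{i\neq a,b}\frac{n_i}{\lambda_i}\Big)\Big(\bar A\lambda_b+\sum_{i\neq a,b}n_i\lambda_i\Big)\equiv1,\qquad A:=n_b+\zeta n_a-\varpi .
\]
By Lemma \ref{lem:alg} this is impossible if $n$ has four nonzero entries. In the other case $A=n_b-\varpi$, and the lemma leaves two options. Either $A=0$ and $|n|=2$, or $n=n_be_b$ and $|A|=1$. Both contradict $|n|\geq3$.

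The poles of $\Theta(\eta,\kappa)$ occur where $\eta/\kappa$ is a non-real sixth root of unity. So, at a generic point of $\Sigma$, the only singular term of $\fm_b,\tau_b$ is $\Theta_{ab}$, and the only singular term of $\fm_a,\tau_a$ is $\Theta_{ba}$. Approaching this point, $\fm_b/\tau_b\to-n_a$ and $\fm_a/\tau_a\to-n_b$. These limits differ.
\end{proof}

\subsection{Choice of the tangential set and of the amplitudes}\label{sec:choice}

\begin{lemma}\label{lem:dio}
For every $\mathtt b>0$ there is $r_0(\mathtt b)$ with the following property. Let $r\geq r_0$, let $\lambda^*\in\Pi$ have nonzero entries, and let $t_\mu\to0$ as $\mu\to0$. Then for small $\mu$ there are $\lambda=\lambda^{(\mu)}\to\lambda^*$ such that the $k_a$ in \eqref{param} belong to $\Lambda$ and $|\lambda(\one)-t_\mu|\le\mu^{\mathtt b}$.
\end{lemma}
\begin{proof}
Let $f(k):=\operatorname{sgn}(k)\sqrt{1+k^2}-k$. Then $|f^{(q)}(k)|\asymp|k|^{-q-1}$ for large $|k|$. Fix small intervals $J_a$ centered at $1/(2\lambda_a^*)$. Choose the $k_a$ independently and uniformly in $\Lambda\cap\mu^{-1}J_a$, and set $\lambda_a:=f(k_a)/\mu$, which agrees with \eqref{param}. Let $\phi_a(\xi):=\mathbb E\,e^{\ii\xi\lambda_a}$.

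We use van der Corput's estimate \cite[Theorems 5.9, 5.11, 5.13]{Tit}. If $q\geq2$, $Q=2^{q-1}$ and $|F^{(q)}|\asymp\mathtt d$ on an interval of length $\ell\geq1$, then the average of $e^{\ii F}$ over the integers of the interval is
\[
O\big(\mathtt d^{1/(2Q-2)}+\ell^{-2/Q}\,\mathtt d^{-1/(2Q-2)}\big).
\]
Here $\ell\asymp\mu^{-1}$ and $\mathtt d=|\xi|\mu^q$. For $1\le|\xi|\le\mu^{-1/2}$ we take $q=2$ and get $O(|\xi|^{-1/2})$. For $\mu^{-1/2}\le|\xi|\le\mu^{-\mathtt b-1}$ we take $2\le q\le\mathtt b+3$ with $\mathtt d\in[\mu^{3/2},\mu^{1/2}]$ and gain a positive power of $\mu$. So there is $\mathtt b'>0$, depending only on $\mathtt b$, such that
\[
|\phi_a(\xi)|\lesssim(1+|\xi|)^{-\mathtt b'}\qquad\text{for }|\xi|\le\mu^{-\mathtt b-1}.
\]
Take $r_0>1/\mathtt b'$, and let $\chi\in C_c^\infty(-1,1)$ be nonnegative with integral one. Then
\[
\mathbb E\Big[\mu^{-\mathtt b}\chi\Big(\frac{\lambda(\one)-t_\mu}{\mu^{\mathtt b}}\Big)\Big]=\frac1{2\pi}\int\hat\chi(\mu^{\mathtt b}\xi)\,e^{-\ii\xi t_\mu}\prod_a\phi_a(\xi)\,d\xi .
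\]
The range $|\xi|\geq\mu^{-\mathtt b-1}$ is negligible because $\hat\chi$ decays rapidly. By dominated convergence, the right side tends to the value at $0$ of the density of $\sum1/(2X_a)$, where the $X_a$ are independent and uniform in $J_a$. This value is positive because $\lambda^*\in\Pi$. So suitable $k_a$ exist for small $\mu$. We conclude by letting the $J_a$ shrink slowly.
\end{proof}

\noindent\textbf{The exponents.} Given $s\geq4$, fix an \emph{irrational} number $\mathtt a>s$ and a multiple $r$ of $3$ with $r\geq\max\{6,r_0(2\mathtt a+1)\}$. The actions will be
\[
I=\eps^2\cI,\qquad \eps:=\mu^{\mathtt a},\qquad \cI_a\asymp1 .
\]
Since $\mathcal D=\lambda(\one)+O(I)$, the equation $\mathcal D=0$ can be solved for $\lambda_r$ as a formal series in $(\mu,I)$. Its coefficients are rational in $\lambda'=(\lambda_1,\dots,\lambda_{r-1})$. Substituting in $G$ we get
\begin{equation}\label{Gpq}
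G|_{\mathcal D=0}=\sum_{l,q\geq0}\mu^l\,G_{l,q}(\lambda',I),
\end{equation}
where $G_{l,q}$ is a homogeneous polynomial of degree $q$ in $I$. By Proposition \ref{prop:Gamma}, some $G_{l,0}$ with $l\le4r$ is nonzero. As $\mathtt a$ is irrational, a unique nonzero term $G_{l_0,q_0}$ minimizes $l+2\mathtt aq$. We set
\begin{equation}\label{e}
\mathtt e:=1+\mathtt ar+l_0+2\mathtt aq_0\le1+\mathtt ar+4r<1+2\mathtt ar .
\end{equation}

We fix a real point $\lambda^*\in\Pi$ at which all the functions in \eqref{denoms} and in Lemma \ref{lem:twist} are finite and nonzero, and at which $G_{l_0,q_0}$ is a nonzero polynomial in $I$. This excludes only countably many proper algebraic sets. From now on $\tau$, $\fm(n)$ and the roots of \eqref{roots} are evaluated at $\lambda^*$. In particular $\tau\neq0$. We also fix $\cI^*\in(0,\infty)^r$ at which that polynomial does not vanish.

\smallskip
\noindent\textbf{The wavenumbers.} By Lemma \ref{lem:dio} we choose $k_a\in\Lambda$ such that
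\begin{equation}\label{tuned}
\lambda\to\lambda^*,\qquad \lambda(\one)=-\eps^2\big(\tau\cdot\cI^*+o(1)\big).
\end{equation}
Let $M\geq3r$ be an integer, to be fixed in Section \ref{sec:end}, and put $n_0:=(M+1)^{M+3}$. For $0<|n|\le2n_0$ we have $|k(n)|\asymp\mu^{-1}$.

The linear modes are the points of $\mathcal M:=\{p=(j,\omega)\in\Lambda\times\R:\ \omega^2=j^2+1\}$. The \emph{tangential set} is $S:=\{\pm(k_a,\omega_a)\}$. Fix $R_0$ such that $R_0-1$ exceeds all $1/|\lambda^*_a|$ and the moduli of all roots of \eqref{roots} with $|n|\le n_0$. A mode $p\notin S$ is called \emph{low} if $\mu|j|\le R_0$. We divide $\mathcal M$ into the following \emph{blocks}:
\[
S,\qquad \text{each low mode by itself},\qquad \{\mu|j|>R_0,\ \omega>0\},\qquad\{\mu|j|>R_0,\ \omega<0\}.
\]
A \emph{pair} $(p,p')$ consists of two modes in different blocks with $j-j'=k(n)$ for some $|n|\le n_0$. This $n$ is unique. We set
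\[
d^0_{pp'}:=\omega-\omega'-\omega(n),\qquad \langle p\rangle:=1+\mu|j|,\qquad \eta_p:=\mu(\omega+j)/2 .
\]

\begin{lemma}\label{lem:div}
There is $\mathtt c>0$ such that the following holds for small $\mu$.
\begin{itemize}
\item[(i)] Every pair satisfies $|d^0_{pp'}|\geq\mathtt c\mu\langle p\rangle$, except possibly when both modes are low, $|n|\geq2$ and $n\notin\Z\one$.
\item[(ii)] Call a pair \emph{critical} if $|d^0_{pp'}|\le\mathtt c\mu^3$. There are $O(1)$ critical pairs. They have $|n|\geq3$, and $(\eta_p,-\eta_{p'})=(\eta_1,\eta_2)+o(1)$ for a suitable ordering of the roots of \eqref{roots}.
\end{itemize}
\end{lemma}
\begin{proof}
If $\langle p\rangle$ exceeds a large constant, then $\omega$ and $\omega'$ have opposite signs and $|d^0|\geq|j|$. If $n=0$, then $|d^0|=2|\omega|$. So we may assume $\langle p\rangle\lesssim1$ and $n\neq0$.

Suppose that one of the modes is tangential, say $p'=\pm(k_a,\omega_a)$, and put $n':=n\pm e_a$. Then $d^0=\omega-\omega(n')$ and $\omega^2-\omega(n')^2=\Delta(n')$. If $|n'|\neq1$ this gives $|d^0|\gtrsim\mu$. If $|n'|=1$, then $p\notin S$ forces $\omega=-\omega(n')$, so $|d^0|\geq2$.

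In general, since $\omega-j=\mu/(2\eta_p)$,
\[
d^0=\frac2\mu\Big(\eta_p-\eta_{p'}-\frac12\lambda^{-1}(n)\Big)=\frac\mu2\Big(\frac1{\eta_p}-\frac1{\eta_{p'}}-2\lambda(n)\Big).
\]
Consider a sequence of pairs with $\mu\to0$, $n$ fixed and $d^0=o(\mu)$. If $n\in\Z\one$, these identities give $|\eta_p|\to\infty$, contrary to $\langle p\rangle\lesssim1$. Otherwise $\eta_p$ and $-\eta_{p'}$ approach the two roots of \eqref{roots}. Then the roots are real and both modes are low. For $|n|=1$ the roots are not real. This proves (i) and the last claim in (ii).

Now fix $n\neq0$ and the signs of $\omega,\omega'$, and regard $d^0$ as a function of $j$ for $|j|\lesssim\mu^{-1}$. In this range $(\sqrt{1+j^2})''\gtrsim\mu^3$. If the signs agree, the function is monotone and its derivative has modulus $\gtrsim\mu^2$. If they differ, it is even about $k(n)/2$ and its second derivative has modulus $\gtrsim\mu^3$. In both cases its distinct values on $\Lambda$ are $\gtrsim\mu^3$ apart, and each is taken at most twice. This bounds the number of critical pairs.

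Finally let $n=n_1+n_2$ with $|n_1|=|n_2|=1$, and put $p_i:=(k(n_i),\omega(n_i))\in S$. The roots of \eqref{roots} are the limits of $\eta_{p_1}$ and $\eta_{p_2}$. So a critical pair would have the same signs as $(p_1,-p_2)$ or $(p_2,-p_1)$. For these signs the function $d^0$ takes the value $0$, and by monotonicity or symmetry it does so only at tangential modes. Its other values have modulus $\gtrsim\mu^3$. Hence no pair with $|n|=2$ is critical.
\end{proof}

\noindent\textbf{The amplitudes.} It suffices to prove the theorem, with $\delta=\mu$ and a fixed $\mathtt N$, along a subsequence of any given sequence $\mu\to0$. We may therefore assume that the number of critical pairs is constant, and that each has a fixed $n$ and a limit
\[
d_*:=\lim d^0_{pp'}/(\mu\eps^2)\in[-\infty,\infty].
\]
For these $n$, the vectors $\fm(n)$ and $\tau$ are linearly independent by Lemma \ref{lem:twist}. So we can choose $\cI^\infty\in(0,\infty)^r$, so close to $\cI^*$ that $G_{l_0,q_0}$ still does not vanish there, with
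\begin{equation}\label{mel}
\tau\cdot\cI^\infty=\tau\cdot\cI^*,\qquad d_*+\fm(n)\cdot\cI^\infty\neq0\quad\text{for every critical pair.}
\end{equation}

From now on all the series of Lemma \ref{lem:formal} are truncated at degree $M$ in $(z,\bar z)$. They are then analytic near $(\lambda,\mu)=(\lambda^*,0)$. By \eqref{twist} and \eqref{tuned}, $\eps^{-2}\mathcal D=\tau\cdot(\cI-\cI^\infty)+o(1)$, uniformly for bounded $\cI$. By the intermediate value theorem we can choose $\cI\to\cI^\infty$ such that
\begin{equation}\label{locked}
\mathcal D=0 .
\end{equation}
The truncation does not affect the terms of \eqref{Gpq} with $q\le r$. Taylor's formula and the choice of $(l_0,q_0)$ therefore give
\begin{equation}\label{gamma}
\gamma:=2\mu\,|\kappa(\one)\,G|\sqrt{I_1\cdots I_r}\asymp\mu^{\mathtt e}.
\end{equation}

\subsection{Dynamics of the resonant model}
We make the substitution \eqref{subst} with $z^0_a=\sqrt{I_a}$, and define
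\[
U:=\mu^3\partial_\kappa^{-1}V,\qquad \rho_\pm:=1+\partial_\kappa\beta^\pm,\qquad D^U_\pm:=\partial_t\pm c(U_x)\partial_x .
\]
The function $U$ is a real trigonometric polynomial in $x$ with zero mean. Its derivatives of order $l$ are $O(\eps\mu^{3-l})$, so $|U|_s\lesssim\mu^3$. Also $\rho_\pm=1+o(1)$ in $C^1$.

The errors caused by the truncation are smooth functions of $z$ that vanish to order $M+1$ at $z=0$, and $\eps\le\mu^4$. Hence $U$ solves \eqref{eq}, and \eqref{eq+}, \eqref{eq-} hold, up to errors $O(\mu^{2M})$ in $C^3$.

\begin{lemma}\label{lem:model}
There is an angle $\varphi(t,x)$ with $\varphi_x=k(\one)\rho_+$ such that
\begin{gather*}
D_+^U\varphi=\gamma\cos\varphi+o(\gamma),\\
D^U_+\log\rho_++\partial_xc(U_x)=-\gamma\sin\varphi+o(\gamma),\qquad
D^U_-\log\rho_--\partial_xc(U_x)=o(\gamma).
\end{gather*}
\end{lemma}
\begin{proof}
Put $\psi^\pm:=x\mp t+\mu\beta^\pm$, so that $\psi^\pm_x=\rho_\pm$. Let $\varphi:=k(\one)\psi^+-\mu\nu(\one)t$. This is the argument of $\prod_az_ae^{\ii\kappa_a\beta^+}$, so the right side of \eqref{eq+} is a function $g(\varphi)$. Up to $O(\mu^{2M})$ in $C^1$, equations \eqref{eq+} and \eqref{eq-} say that $D^U_+\psi^+=\mu^2g(\varphi)$ and that $D^U_-\psi^-$ is constant. Hence
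\[
D^U_+\varphi=\mathcal G(\varphi)+O(\mu^{2M-1}),\qquad \mathcal G:=\mu\big(\kappa(\one)g-\nu(\one)\big).
\]
By \eqref{defG}, \eqref{locked} and \eqref{gamma}, $\mathcal G=\pm\gamma\cos\varphi+O(\mu\eps^{2r})$ in $C^1$. The last term is $o(\gamma)$ by \eqref{e}. We obtain the plus sign by adding $\pi$ to $\varphi$ if necessary. The other two identities follow by differentiating in $x$. The truncation errors are $o(\gamma)$ provided $M>\mathtt e$, which we assume.
\end{proof}

Thus the rays of the right-going family obey the model \eqref{toy}, and $\{\varphi=\pi/2\}$ is the diffusion channel.

\subsection{Approximation argument}

\begin{proposition}\label{prop:lin}
For small $\mu$, every smooth solution on $[0,t]$ of
\begin{equation}\label{lin}
h_{tt}-h_{xx}+h=\partial_x\big(\sigma'(U_x)h_x\big)+F
\end{equation}
satisfies
\[
|h(t)|_*\le C\int_0^t\|F\|_{H^{-1/2}}+\mu^{-3}(1+t)^4\Big(|h(0)|_*+\int_0^t\big(\|F\|_{H^{-2}}+\mu^M|h|_2\big)\Big).
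\]
\end{proposition}

It matters that $C$ does not depend on $s$ or $M$.

\begin{proof}
\noindent\textbf{Complex coordinates.} For $p=(j,\omega)\in\mathcal M$ let
\[
y_p:=\frac{\omega\hat h_j+\ii\,\partial_t\hat h_j}{\sqrt{2|\omega|}},\qquad f_p:=-\frac{\hat F_j}{\sqrt{2|\omega|}},\qquad \varsigma_p:=\operatorname{sgn}\omega .
\]
Let $\ell^2_i$ be the $\ell^2$ space with weight $\langle p\rangle^i$. The norms $\|y\|_{\ell^2}$ and $\|f\|_{\ell^2}$ are equivalent to $|h|_*$ and $\|F\|_{H^{-1/2}}$, with constants depending only on $L$. Moreover $\|y\|_{\ell^2_1}\lesssim|h|_2$ and $\|f\|_{\ell^2_{-2}}\lesssim\mu^{-2}\|F\|_{H^{-2}}$.

Let $\mathsf a=2\mu^2V+O(\mu^4\eps^2)$ be the Taylor polynomial of degree $M$ in $(z,\bar z)$ of $\sigma'(\mu^2V)$. Up to an error $O(\mu^{2M}|h|_2)$ in $\ell^2$, equation \eqref{lin} reads
\[
\ii\dot y=(\sD^0+\cA)y+f,\qquad \sD^0:=\operatorname{diag}(\omega),\qquad \cA_{pp'}:=\frac{jj'\varsigma_{p'}}{2\sqrt{|\omega\omega'|}}\,\hat{\mathsf a}_{j-j'}(t).
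\]

We call a matrix $X(t)$ \emph{admissible} if $\varsigma X$ is Hermitian and each nonzero entry satisfies $j-j'=k(n)$ and $X_{pp'}(t)=X_{pp'}(0)e^{-\ii\Omega(n)t}$ for some $|n|\le n_0$. We write $X=O_i(\mathsf r)$ if $|X_{pp'}|\lesssim\mathsf r\langle p\rangle^i$. Each row and column has $O(1)$ nonzero entries, and $\langle p\rangle\asymp\langle p'\rangle$ on them. So such a matrix maps $\ell^2_{i'+i}$ to $\ell^2_{i'}$ with norm $O(\mathsf r)$. The matrix $\cA$ is admissible. Expanding in $z$,
\[
\cA=\cA_1+\cA_2+O_1(\mu\eps^3),\qquad \cA_l=O_1(\mu\eps^l),
\]
where $\cA_1$ has harmonics $|n|=1$ and $\cA_2$ has harmonics $|n|\in\{0,2\}$.

\smallskip
\noindent\textbf{Block diagonalization.} Let $\sD$ be constant, real and diagonal. The substitution $y\to e^{\ii X}y$ changes a generator $\sD+\mathcal P$ into
\begin{equation}\label{Lie}
\sD+\sum_{l\geq0}\frac{(-\ii)^l}{l!}\operatorname{ad}_X^l\mathcal P+\sum_{l\geq0}\frac{(-\ii)^l}{(l+1)!}\operatorname{ad}_X^l\big(\dot X+\ii[\sD,X]\big).
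\end{equation}
The entries of $\dot X+\ii[\sD,X]$ are $\ii(\sD_p-\sD_{p'}-\Omega(n))X_{pp'}$. We perform $M+2$ such substitutions, each with an admissible $X=O_0(\mu^2)$. Each time we keep the terms $l\le M$. The discarded terms have norm $O(\mu^{2M})$ from $\ell^2_1$ to $\ell^2$, and later substitutions preserve this bound. Each step multiplies the largest $|n|$ by at most $M+1$, so the retained matrices are admissible.

In the first step we take $X_{pp'}=\ii(\cA_1)_{pp'}/d^0_{pp'}$ for modes in different blocks, and $X_{pp'}=0$ otherwise. In the second step we remove the resulting quadratic terms between different blocks in the same way. By Lemma \ref{lem:div}, the two generators are $O_0(\eps)$ and $O_0(\eps^2\mu^{-2})$. Since $\Omega-\omega=O(\mu\eps^2)$, we arrive at $\sD+\cZ+R$, where:
\begin{itemize}
\item $\cZ=O_1(\mu\eps)$ is block diagonal, and its entries at low modes are $O(\eps^3/\mu)$;
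\item $R=O_1(\mathsf r)$, with $\mathsf r=\eps^3/\mu$, only connects different blocks;
\item $\sD_p=\omega$, except at low modes, where we include the quadratic terms.
\end{itemize}
Explicitly, at a low mode,
\begin{align*}
\sD_p-\omega&=\sum_{p'}\frac{(\cA_1)_{pp'}(\cA_1)_{p'p}}{d^0_{pp'}}+(\cA_2)_{pp}\\
&=\frac{2\mu^4j^2}\omega\sum_{b,\pm}\frac{(j\pm k_b)^2I_b}{(\omega\pm\omega_b)^2-(j\pm k_b)^2-1}+O(\mu^3\eps^2).
\end{align*}
Here we summed over the two signs of $\omega'$ and used that $V$ has no harmonic $0$. By Lemma \ref{lem:div}(i) this quantity is $O(\mu\eps^2)$. If $\eta_p\to\eta\neq0$, then by \eqref{Theta} it equals $\mu\eps^2\big(\sum_b\Theta(\eta,\kappa_b)\cI_b+o(1)\big)$.

Let $d_{pp'}:=\sD_p-\sD_{p'}-\Omega(n)=d^0_{pp'}+O(\mu\eps^2)$. The function $\Theta$ is odd in $\eta$. So, by \eqref{twist} and \eqref{mel}, every critical pair satisfies
\[
d_{pp'}/(\mu\eps^2)\to d_*+\fm(n)\cdot\cI^\infty\neq0 .
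\]
Hence $|d_{pp'}|\gtrsim\mu\eps^2$ for all pairs of low modes, and $|d_{pp'}|\gtrsim\mu\langle p\rangle$ for all other pairs.

Now take $X_{pp'}=\ii R_{pp'}/d_{pp'}$. Write $X=X'+X''$, where $X'$ contains the entries between two low modes. Then $X'=O_0(\mathsf r\mu^{-1}\eps^{-2})$ and $X''=O_0(\mathsf r/\mu)$. The commutator $[X',\cZ]$ involves only the entries of $\cZ$ at low modes. Therefore
\[
[X',\cZ],\ [X'',\cZ],\ [X,R]=O_1(\mathsf r\,\eps\mu^{-2}).
\]
We add the block diagonal part of the new terms in \eqref{Lie} to $\cZ$. The generator then has the same form as before, with $\mathsf r$ replaced by $\mu^2\mathsf r$. After $M$ such steps we obtain an operator $\Phi(t)$, with $\Phi^{\pm1}=\mathrm{Id}+o(1)$ on $\ell^2_{-2}$, $\ell^2$ and $\ell^2_1$, such that $\tilde y:=\Phi^{-1}y$ solves
\begin{equation}\label{reduced}
\ii\dot{\tilde y}=(\sD+\cZ)\tilde y+\Phi^{-1}f+O_{\ell^2}(\mu^{2M}|h|_2).
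\end{equation}

\smallskip
\noindent\textbf{Normal modes.} On every block other than $S$ the sign $\varsigma$ is constant, so $\sD+\cZ$ is Hermitian there. The part $\tilde y^\perp$ of $\tilde y$ outside $S$ thus satisfies
\begin{equation}\label{normal}
\|\tilde y^\perp(t)\|_{\ell^2}\le2\|y(0)\|_{\ell^2}+\int_0^t\big(2\|f\|_{\ell^2}+\mu^M|h|_2\big).
\end{equation}

\smallskip
\noindent\textbf{Tangential modes.} The function $U$ is an approximate solution for every $z^0=O(\eps)$ in \eqref{subst}. Its derivatives with respect to $\operatorname{Re}z^0_a$ and $\operatorname{Im}z^0_a$ are $2r$ solutions of \eqref{lin} with $F=O(\mu^{2M}(1+t))$.

The vector $y$ associated with $U$ is a function of $z(t):=(z^0_ae^{-\ii\Omega_at})_a$ alone. After division by $\mu^{5/2}$, its differential equals, up to $O(\eps)$ in $\ell^2_1$, a diagonal map from the variables $(z,\bar z)$ onto $\mathbb C^S$ with entries of modulus $\asymp1$. The Jacobian of $z^0\mapsto z(t)$ and its inverse are $O(1+t)$.

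Apply $\mu^{-5/2}\Phi^{-1}$ to the $2r$ solutions and restrict to $S$. This gives a square matrix $\Xi(t)$ with
\[
\|\Xi\|+\|\Xi^{-1}\|\lesssim1+t,\qquad \ii\dot\Xi=(\sD+\cZ)|_S\,\Xi+O(\mu^M(1+t)).
\]
Let $\tilde y^S$ be the restriction of $\tilde y$ to $S$. Since $\langle p\rangle\lesssim1$ on $S$, equation \eqref{reduced} gives
\[
\Big|\frac d{dt}\,\Xi^{-1}\tilde y^S\Big|\lesssim(1+t)\|f\|_{\ell^2_{-2}}+(1+t)^3\mu^M|h|_2 .
\]
We integrate, multiply by $\Xi$ and add \eqref{normal}. The spare factor $\mu^{-1}$ in the statement absorbs the implicit constants.
\end{proof}

The nonlinear terms will be estimated with the inequalities
\begin{equation}\label{interp}
\|f\|_{L^\infty}^2+\|f^2\|_{H^{1/2}}\le C\|f\|_{C^1}\|f\|_{H^{-1/2}},\qquad \|f\|_{L^2}^2\le C\|f\|_{C^1}^{2/3}\|f\|_{H^{-1/2}}^{4/3}.
\end{equation}
The last one is interpolation. For the first, let $f_K$ be the Littlewood--Paley pieces of $f$. We have $\|f\|_{L^\infty}\le CK\|f\|_{H^{-1/2}}+CK^{-1}\|f\|_{C^1}$ for all $K\geq1$, and we optimize in $K$. Next, $f^2=\sum_Kf_K(f_{\le K}+f_{<K})$, and the $K$-th term has frequencies at most $CK$. Hence
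\[
\|f^2\|_{H^{1/2}}^2\le C\sum_KK\|f_K\|_{L^\infty}^2\|f_{\le K}\|_{L^2}^2\le C\|f\|_{C^1}^2\sum_KK^{-1}\|f_{\le K}\|_{L^2}^2\le C\|f\|_{C^1}^2\|f\|_{H^{-1/2}}^2 .
\]

\subsection{Conclusion of the proof}\label{sec:end}
Let $\vartheta\in(0,1/100)$ be a constant that depends only on the equation and is fixed in \eqref{action} below. Put $\iota:=\vartheta/s$. Choose a positive $N\in\Lambda$ with $N\asymp\mu^{-(\mathtt e+1)/\vartheta}$, and set
\[
w_0:=N^{-s},\qquad T:=\gamma^{-1}\log(1/w_0).
\]
For small $\mu$, the numbers $\mu^{-1}$, $\gamma^{-1}$ and $1+T$ are at most $N^\vartheta$. We now fix $M\geq3r$ with $M>(s+3)(\mathtt e+1)/\vartheta$, so that $\mu^M\le w_0N^{-3}$. This is not circular, because $\mathtt e$ and $\vartheta$ do not depend on $M$.

Since $k(\one)\neq0$, there is $x_0$ with $\varphi(0,x_0)=\pi/2$. We take the data
\begin{equation}\label{data}
u(0)=U(0),\qquad u_t(0)=U_t(0)+w_0N^{-1}\sin N(x-x_0).
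\end{equation}
They satisfy $|u(0)|_s\le\mu^2$. The argument below applies to all smooth data within $\mu^M$ of \eqref{data} in $C^2\times C^1$. For $h:=u-U$ we have
\[
|h(0)|_1\le2w_0N^{-1},\qquad |h(0)|_*\le Cw_0N^{-3/2}.
\]

Let $T_*<T_{\max}$ with $T_*\le T$. We make the bootstrap assumption
\begin{equation}\label{boot}
|h(t)|_1\le\mathcal B(t):=N^{-1/4}\min\{1,\ w_0e^{3\gamma t/2}\}\qquad\text{on }[0,T_*].
\end{equation}

\smallskip
\noindent\textbf{Riccati equations.} Let $D_\pm:=\partial_t\pm c(u_x)\partial_x$. The Riemann invariants $R_\pm:=u_t\mp\int_0^{u_x}c$ satisfy $D_\pm R_\pm=-u$. As in \cite{Lax}, we differentiate in $x$ and find that $W_\pm:=\sqrt c\,(u_{tx}\mp c\,u_{xx})$ satisfy
\[
D_\pm W_\pm=\alpha W_\pm^2-\sqrt c\,u_x,\qquad \alpha:=\frac{c'}{2c^{3/2}},
\]
where $c$ and $c'$ are evaluated at $u_x$. The corresponding quantities $W^U_\pm$ for $U$ satisfy the same equations up to $O(\mu^{2M})$. By Lemma \ref{lem:model},
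\[
2\alpha(U_x)W^U_\pm=D^U_\pm\log c(U_x)\mp2\partial_xc(U_x)=D^U_\pm\log\big(c(U_x)\rho_\pm^2\big)+a_\pm+o(\gamma),
\]
with $a_+:=2\gamma\sin\varphi$ and $a_-:=0$. Define
\[
Z_\pm:=\frac{W_\pm-W^U_\pm}{c(U_x)\rho_\pm^2}.
\]
We subtract the two Riccati equations. We use that $D_\pm-D^U_\pm=O(|h|_1)\partial_x$, that $U$ is bounded in $C^3$, and that $N^{-1/4}=o(\gamma^2)$. By \eqref{boot} we obtain
\begin{equation}\label{ric}
D_\pm Z_\pm=\big(a_\pm+o(\gamma)\big)Z_\pm+\big(\tfrac12+o(1)\big)Z_\pm^2+o(\gamma^2)\min\{1,\,w_0e^{3\gamma t/2}\}.
\end{equation}
Moreover
\begin{equation}\label{Zh}
Z_\pm(0,x)=w_0\big(\cos N(x-x_0)+o(1)\big),\qquad |h|_2\le C\big(\|Z_+\|_{L^\infty}+\|Z_-\|_{L^\infty}+|h|_1\big).
\end{equation}

Define $T_1<T_2$ by
\[
3w_0e^{(2+2\iota)\gamma T_1}=\iota\gamma,\qquad \tfrac12w_0e^{(2-2\iota)\gamma T_2}=20\gamma .
\]
Comparison along characteristics in \eqref{ric} gives
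\begin{equation}\label{up1}
|Z_\pm|\le3w_0e^{(2+2\iota)\gamma t}\qquad\text{for }t\le\min\{T_1,T_*\}.
\end{equation}
Indeed, at a first time of equality we would have $D_\pm|Z_\pm|\le(2+\iota+o(1))\gamma|Z_\pm|$.

Wherever $|Z_\pm|\geq20\gamma$, equation \eqref{ric} gives $D_\pm Z_\pm\geq Z_\pm^2/6$. Since $u$ is smooth up to $T_*$, it follows that
\begin{equation}\label{up2}
-20\gamma\le Z_\pm\le\max\Big\{20\gamma,\ \frac6{T_*-t}\Big\}\qquad\text{for }t<T_* .
\end{equation}

\smallskip
\noindent\textbf{Drift along the channel.} Follow the right-going characteristic of $u$ that starts at $x_0$. Since $|h|_1|\varphi_x|\lesssim N^{-1/4}\mu^{-1}=o(\gamma)$, along it we have $D_+\varphi=\gamma\cos\varphi+o(\gamma)$. The point $\pi/2$ is attracting, so $\varphi=\pi/2+o(1)$ and $a_+=(2+o(1))\gamma$ throughout. Comparison in \eqref{ric} now gives
\[
Z_+\geq\tfrac12w_0e^{(2-2\iota)\gamma t}
\]
on this characteristic. If $T_*>T_2$, then $Z_+\geq20\gamma$ at time $T_2$, and $D_+Z_+\geq Z_+^2/6$ afterwards. In every case,
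\begin{equation}\label{life}
T_*\le T_2+\gamma^{-1}<T,\qquad \gamma(T_*-T_1)\le2\iota\log(1/w_0)=2\vartheta\log N .
\end{equation}

\smallskip
\noindent\textbf{Improving the bootstrap assumption.} First let $t\le T_*-1$. For small $\mu$ we have $w_0e^{3\gamma T_1}\geq w_0(\iota\gamma/3w_0)^{6/5}\geq1$. So \eqref{Zh}--\eqref{life} give
\begin{equation}\label{h2}
|h(t)|_2\le C\min\{1,\,w_0e^{3\gamma t}\},\qquad \int_0^t|h|_2\le C(1+\vartheta\log N+\log T)\le C\vartheta\log N .
\end{equation}
The function $h$ solves \eqref{lin} with $F=\partial_x\big(q(U_x,h_x)h_x^2\big)+O(\mu^{2M})$, where $q$ is smooth. By \eqref{interp} and \eqref{h2},
\[
\|F\|_{H^{-1/2}}\le C|h|_2|h|_*+\mu^M,\qquad \|F\|_{H^{-2}}\le C|h|_*^{4/3}+\mu^M .
\]
Let $Y(t):=\sup_{[0,t]}|h|_*$. Proposition \ref{prop:lin} yields
\[
Y(t)\le C\int_0^t|h|_2\,Y+CN^{8\vartheta}\big(w_0N^{-3/2}+Y(t)^{4/3}\big).
\]
By \eqref{boot} we have $Y\le CN^{-1/4}$, and $8\vartheta<1/12$. So the last term is absorbed by the left side. Gronwall's lemma and \eqref{h2} then give
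\begin{equation}\label{action}
Y(t)\le N^{C\vartheta}w_0N^{-3/2}\le w_0N^{-1},
\end{equation}
once $\vartheta$ is fixed so that $C\vartheta\le1/2$. By \eqref{interp} and \eqref{h2},
\[
|h(t)|_1\le C\big(|h|_2\,|h|_*\big)^{1/2}\le CN^{-1/4}\mathcal B(t).
\]

It remains to treat the interval $[t_0,T_*]$, where $t_0:=\max\{0,T_*-1\}$. The differences of the Riemann invariants of $u$ and $U$ satisfy $|D_\pm(R_\pm-R^U_\pm)|\le C|h|_1+\mu^M$, and $\|h_t\|_{L^\infty}\le|h|_1$. Gronwall's lemma gives $|h(t)|_1\le C(|h(t_0)|_1+\mu^M)$ on this interval. Since $\mathcal B$ is nondecreasing, we conclude that $|h|_1\le\mathcal B/2$ on all of $[0,T_*]$.

\smallskip

By continuity, \eqref{boot} holds for every $T_*<T_{\max}$ with $T_*\le T$. Then \eqref{life} shows that
\[
T_{\max}\le T_2+\gamma^{-1}\le\mu^{-\mathtt e-1},\qquad \sup_{t<T_{\max}}|u(t)|_1\le\mu^2 .
\]
By the continuation criterion, one of $W_\pm$ is unbounded. Both are bounded from below by \eqref{up2}. Hence $u_{tx}=(W_++W_-)/(2\sqrt c)$ is unbounded. Undoing the initial rescaling, we obtain Theorem \ref{thm:KG} with $\delta=\mu$ and $\mathtt N=\mathtt e+2$. \qed

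\section{Proof of Theorem \ref{thm:EP}}

Let $\mathbf e$ be a unit vector parallel to a nonzero vector of the dual lattice of the torus. We look for solutions with $\mathbf v=\mathrm v\,\mathbf e$ that depend only on $t$ and on the coordinate $X$ in the direction $\mathbf e$. They are irrotational and have some period $L$ in $X$.

Let $u(t,x)$ be an $L$-periodic solution of
\begin{equation}\label{lagr}
u_{tt}+\partial_x\,p\Big(\frac1{1+u_x}\Big)+u=0,
\end{equation}
with $u_x$ small and with data of zero mean. The mean of $u$ solves the harmonic oscillator equation, so it vanishes for all times. Set
\[
X=x+u(t,x),\qquad \varrho=\frac1{1+u_x},\qquad \mathrm v=u_t,\qquad \phi_X=-u .
\]
The potential $\phi$ is periodic, because $\int\phi_X\,dX=-\int u(1+u_x)\,dx=0$. It satisfies $\phi_{XX}=-u_x/(1+u_x)=\varrho-1$. The continuity equation holds because $\varrho\,dX=dx$. Since $\varrho^{-1}\partial_X=\partial_x$, the momentum equation is \eqref{lagr}. So we have a neutral solution of \eqref{EP}.

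Equation \eqref{lagr} has the form \eqref{KG} with $c(v)^2=K\mathtt g\,(1+v)^{-\mathtt g-1}$. At $v=0$,
\[
c'\neq0,\qquad \frac{c\,c''}{(c')^2}=\frac{\mathtt g+3}{\mathtt g+1}\neq3,
\]
so \eqref{H} holds. A dilation of $(t,x,u)$ turns the period into $2\pi$ and changes only the mass, which is arbitrary in Theorem \ref{thm:KG}. We apply that theorem with regularity $\max\{s+1,4\}$ and with sufficiently small data. Then $(\varrho_0-1,\mathbf v_0)$ is as small as required in $C^s$, and $(\varrho-1,\mathbf v)$ stays small in $L^\infty$. Finally, $\mathrm v_X=u_{tx}/(1+u_x)$ is unbounded as $t\to T_{\max}<\infty$. \qed

\end{document}
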